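\documentclass[12pt,letterpaper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,palatino}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\newcommand{\sumD}[1]{\sideset{}{^{#1}}\sum}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}

\title[$A_2$ exponents in arbitrarily many parameters]{$A_2$ Exponents for Singular Integrals and the Strong Maximal Function in Arbitrarily Many Parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

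\begin{document}

\begin{abstract}
We prove that, in any number $n$ of parameters, the strong maximal operator has norm $O([w]_{A_2}^{1+\eta})$ on $L^2(w)$ for every $\eta>0$. The exponent $1$ is optimal, whereas iterating the one-parameter theory gives $n$. We also show that the norm of the $n$-fold Hilbert transform can be as large as $[w]_{A_2}^{3/2-1/(2n)}$, and that every paraproduct free $n$-parameter singular integral obeys the bound $[w]_{A_2}^{3/2}$ up to a logarithmic factor. Thus the $A_2$ theorem fails in several parameters, and $3/2$ is the optimal exponent when $n$ is arbitrary.
\end{abstract}

\maketitle

\section{Introduction}

Weighted inequalities for singular integrals on product spaces go back to Fefferman and Stein \cite{FS}, who treated convolution operators, and to Fefferman \cite{Fe}, who treated the class of Journ\'e \cite{Jo}. The quantitative theory is well understood in one parameter. There the norm on $L^2(w)$ grows linearly with $[w]_{A_2}$ for the maximal function \cite{Bu}, the dyadic square function \cite{HTV} and the Hilbert transform \cite{Pe}. Hyt\"onen \cite{Hy} proved the same for all Calder\'on--Zygmund operators by representing them through dyadic shifts.

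Hyt\"onen's representation was extended to two parameters by Martikainen \cite{Ma} and to any number of parameters by Ou \cite{Ou}. It is natural to ask what becomes of the $A_2$ theorem for which it was invented. In two parameters, the representation gives a dyadic proof of weighted boundedness \cite{HPW}, and explicit exponents appear in \cite{BP, DKPS}. For the strong maximal function and the $n$-fold Hilbert transform, however, iteration only places the exponent between $1$ and $n$; see \cite{LPR} for a discussion of the maximal function. The usual route to sharp bounds is closed, since sparse domination fails for rectangles \cite{BCOR}.

The first difficulty is geometric. One has to count the rectangles of a sparse family that contain a point which is typical for the weight. Treating the parameters one at a time loses a factor $[w]_{A_2}$ in each of them. In the plane two crossing rectangles differ in a one-parameter way, but for $n\geq3$ they do not. We handle this by an induction over all splittings of the parameters into two groups.

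The second difficulty is the absence of stopping times. We replace them by an integration by parts, which moves Haar differences from one function onto others at a logarithmic cost. Its ancestors are the cutoff arguments of Brossard \cite{Br} and Merryfield \cite{Me}, and it uses the kind of convexity that is familiar from Bellman function proofs such as \cite{HTV, BO}. The maximal function needs a further covering argument, because a sparse family that covers a level set well for Lebesgue measure may miss most of its weighted measure.

We have two main results. The optimal $A_2$ exponent of the strong maximal function is $1$ in every number of parameters. The exponent of the $n$-fold Hilbert transform is at least $3/2-1/(2n)$. A companion upper bound shows that it is at most $3/2$, so these exponents tend to $3/2$. The same number governs matrix weights \cite{DPTV}. We do not determine the exact exponent of the $n$-fold Hilbert transform for fixed $n\geq2$. For other recent work on the geometry of families of rectangles, see \cite{Ma2}.

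Sections \ref{class} and \ref{remark} contain definitions and standard reductions. The theorems are stated in section \ref{theorems} and proved in sections \ref{sio}, \ref{maximal} and \ref{lower}. The last section lists what remains open.

\section{A class of $n$-parameter weights and operators}\label{class}

We work in $\R^{d_1}\times\cdots\times\R^{d_n}$ and write $[n]=\{1,\dots,n\}$. A rectangle is a product $R=I_1\times\cdots\times I_n$ of cubes. For $A\subset[n]$ we write $I_A=\prod_{c\in A}I_c$, and $x_A$ for the corresponding variables. The average of $f$ over $R$ is $f_R$.

\subsection{Weights}
Let
\[
Mf=\sup_R|f|_R1_R,\qquad [w]_{A_p}=\sup_R w_R\big((w^{-1/(p-1)})_R\big)^{p-1}.
\]
Throughout, $\sigma=1/w$. We let $Q\geq[w]_{A_2}$ be larger than a suitable constant, and put $L=\log Q$. Exponents denoted by $C$ depend only on $n$ and the dimensions, and may change from line to line.

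\subsection{Square functions}
Fix a product dyadic grid, with cancellative Haar functions satisfying $|h_I|=|I|^{-1/2}1_I$. Let $G$ take values in a Hilbert space.We write $\Delta_{I_A}G$ for the vector with entries $|I_A|^{-1/2}\int Gh\,dx_A$, where $h$ runs over the tensor products of cancellative Haar functions of the cubes $I_c$, $c\in A$. It is a function of $x_{A^c}$. Set
\[
\partial_AG(R)=\big|(\Delta_{I_A}G)_{I_{A^c}}\big|,\qquad
\cS_AG=\Big(\sum_{I_A}1_{I_A}\big(M_{A^c}|\Delta_{I_A}G|\big)^2\Big)^{1/2},
\]
where $M_{A^c}$ is the dyadic strong maximal operator in $x_{A^c}$. Thus $\partial_\emptyset G(R)=|G_R|$, and $\cS_\emptyset$ is the dyadic strong maximal operator. We abbreviate $\partial=\partial_{[n]}$. The operator $\cS=\cS_{[n]}$ is the dyadic square function.

\subsection{Singular integrals}
A cancellative shift is an operator of the form
\[
Sf=\sum_K\sum_{I,J\subset K}a_{IJK}\pair f{h_I}h_J,\qquad |a_{IJK}|\leq\frac{\sqrt{|I||J|}}{|K|}.
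\]
Here $I,J,K$ are dyadic rectangles, the Haar functions are cancellative in every parameter, and the side lengths of $I$ and $J$ are in fixed ratios to those of $K$.

Ou's theorem \cite[Theorem 4.1]{Ou} says that an operator satisfying the full kernel, partial kernel and BMO/WBP assumptions of that paper is an average over random grids of sums of shifts, with summable scalar coefficients.

\begin{defn}
An operator in Ou's class is \emph{paraproduct free} if it has such a representation using only cancellative shifts.
\end{defn}

By \cite{Hy}, this includes all tensor products of Calder\'on--Zygmund operators $T_c$ with $T_c1=T_c^*1=0$. In particular it includes the $n$-fold Hilbert transform $H=H_1\otimes\cdots\otimes H_n$.

\section{A remark on the reduction to step functions}\label{remark}

The operator $M$ is dominated by finitely many dyadic versions of itself. So all our upper bounds reduce to finite sums over the dyadic subrectangles of one fixed rectangle.

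We may also assume that $f$ and $w$ are step functions. Indeed, let $E_N$ average over the cubes of side $2^{-N}$, and put $w_N=\exp(E_N\log w)$. By Jensen's inequality, the dyadic characteristic of $w_N$ is at most $Q$. Moreover $w_N\to w$ and $1/w_N\to\sigma$ in $L^1_{\rm loc}$. In sections \ref{sio} and \ref{maximal}, rectangles and $M$ are dyadic in this sense.

Fix a smallest scale, on which all functions in a given argument are constant. For $D\subset[n]$, a \emph{$D$-rectangle} is a rectangle whose sides outside $D$ have this smallest size. Its \emph{children} are obtained by halving its sides in $D$. If $D=\emptyset$, it is its own child. We write $\sum^D$ for a sum over $D$-rectangles. A child $P'$ of $P$ satisfies $\sigma_P/Q\lesssim\sigma_{P'}\lesssim\sigma_P$.

We will use four standard facts. First, iterating the one-parameter bounds of \cite{Bu, HTV} gives
\begin{equation}\label{crude}
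\|\cS_AG\|_{L^2(w)}\lesssim Q^C\|G\|_{L^2(w)}.
\end{equation}
By extrapolation, $\cS_A$ is also bounded on $L^4(w)$, with a bound depending only on $Q$.

Second, iterating the sharp reverse H\"older inequality \cite{HyP}, we find that for $0<\eps\leq c/Q$ and $E\subset R$,
\begin{equation}\label{RH}
[w^{1+\eps}]_{A_2}\lesssim Q^2,\qquad \frac{w(E)}{w(R)}\lesssim\Big(\frac{|E|}{|R|}\Big)^{c/Q}.
\end{equation}

Third, Jensen's inequality gives
\begin{equation}\label{power}
(w^t)_R\approx w_R^t\approx\sigma_R^{-t},\qquad[w^t]_{A_2}\lesssim1\qquad(|t|\leq1/L).
\end{equation}

Finally, suppose that $D=A_1\cup\dots\cup A_m$. Choose disjoint sets $A_j'\subset A_j$ with union $D$. For $x\in P$ we have $\partial_{A_j}G(P)\lesssim M_{(A_j')^c}|\Delta_{I_{A_j'}}G|(x)$. Hence
\begin{equation}\label{hybrid}
\sumD{D}_{P\ni x}\prod_j\partial_{A_j}G^j(P)^2\lesssim\prod_j\cS_{A_j'}G^j(x)^2.
\end{equation}

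\section{Multi-parameter $A_2$ theorems}\label{theorems}

\begin{thm}\label{Max}
For every $n$ and every $\eta>0$,
\[
\|M\|_{L^2(w)\to L^2(w)}\lesssim_\eta[w]_{A_2}^{1+\eta}.
\]
\end{thm}

\begin{thm}\label{SIO}
For every $n$, and every paraproduct free $n$-parameter operator $T$,
\[
\|\cS\|_{L^2(w)\to L^2(w)}\lesssim QL^C,\qquad \|T\|_{L^2(w)\to L^2(w)}\lesssim_T Q^{3/2}L^C.
\]
\end{thm}

\begin{thm}\label{Low}
For every $n\geq2$ there are arbitrarily large $Q$, and weights $w$ on $\R^n$ with $[w]_{A_2}\leq Q$, such that
\[
\|H_1\otimes\cdots\otimes H_n\|_{L^2(w)\to L^2(w)}\gtrsim Q^{\frac32-\frac1{2n}}.
\]
\end{thm}

Consequently, $3/2$ is the infimum of the exponents that are valid for all $n$ in the paraproduct free class. The usual extrapolation argument (see \cite{Du}) has the following consequence.

\begin{cor}\label{Lp}
For $1<p\leq2$ and $\eta>0$, the norm of $M$ on $L^p(w)$ is $\lesssim[w]_{A_p}^{1/(p-1)+\eta}$, and $1/(p-1)$ cannot be lowered. For $1<p<\infty$, the norm of a paraproduct free operator on $L^p(w)$ is $\lesssim[w]_{A_p}^{\frac32\max(1,\frac1{p-1})+\eta}$.
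\end{cor}

\begin{proof}
Let $p<2$, and let $B<\infty$ be the norm of $M$ on $L^p(w)$. Put $\rho=\sum_{k\geq0}(2B)^{-k}M^k|f|$ and $W=w\rho^{p-2}$. Since $M\rho\leq2B\rho$, H\"older's inequality gives $[W]_{A_2}\leq(2B)^{2-p}[w]_{A_p}$. It also gives
\[
\|g\|_{L^p(w)}\lesssim\|g\|_{L^2(W)}\|f\|_{L^p(w)}^{1-p/2},\qquad\|f\|_{L^2(W)}\leq\|f\|_{L^p(w)}^{p/2}.
\]
Taking $g=Mf$ yields $B\lesssim(B^{2-p}[w]_{A_p})^{1+\eta}$, which is the first bound after renaming $\eta$. Taking $g=Tf$ yields the second, and duality covers $p>2$. For optimality, use the examples of \cite{Bu} in the first variable.
\end{proof}

\section{Proof of Theorem \ref{SIO}}\label{sio}

\subsection{Overlap of rectangles}

A \emph{packing} is a finite family $e=(e_R)$ of nonnegative step functions, with $e_R$ supported in $R$ and $\sum e_R\leq1$. A rectangle may occur several times. We put
\[
\lambda_R=(e_R)_R,\qquad N_e(P)=\sum_{R\supset P}\lambda_R,\qquad N_e(x)=\sum_{R\ni x}\lambda_R,
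\]
and discard the rectangles with $\lambda_R=0$.

A \emph{$\Lambda$-count on $R$} is a function $\Lambda N_{e'}$, where $e'$ is a packing made of subrectangles of $R$. A count increases when $P$ shrinks. Averages of $\Lambda$-counts are $\Lambda$-counts. The constants $\Lambda$ add under sums and multiply under tensor products.

The next lemma involves no weight. It says that if many rectangles contain a point, then most of them see a comparably large overlap inside themselves.

\begin{lem}\label{overlap}
Let $e$ be a packing and $K\geq2$ a power of $2$. For every $R$ in $e$ there is a $C(\log 2K)^C$-count $D_R$ on $R$, at least $1$ on the subrectangles of $R$, such that
\[
\sum_{R\supset P,\ D_R(P)\leq k}\lambda_R\leq k\qquad\text{for all $P$ and all $1\leq k\leq K$}.
\]
\end{lem}

\begin{proof}
It suffices to obtain the bound $C(\log2K)^Ck$, since we can then multiply $D_R$ by this loss. We use induction on $n$.

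Let $[n]=A\sqcup B$ with both sets nonempty. For fixed $x_A$, the functions $e_R(x_A,\cdot)$ form a packing in the variables $x_B$. Call its weights $\lambda_R(x_A)$; their average over $I_A$ is $\lambda_R$. The inductive hypothesis, with $2K$ in place of $K$, provides counts $D_{R,x_A}$ on $I_B$. Define the averaged count
\[
D_R^B=\frac1{\lambda_R|I_A|}\int_{I_A}\lambda_R(x_A)D_{R,x_A}\,dx_A .
\]

Now fix $R=I_A\times I_B$ and a power of two $1\leq k\leq K$. Consider the rectangles $R'=I_A'\times I_B'$ of $e$ such that
\begin{equation}\label{cross}
I_A'\subset I_A,\qquad I_B'\supset I_B,\qquad D_{R'}^B(I_B)\leq k.
\end{equation}
For these, put
\[
g_{R'}(x_A)=\lambda_{R'}(x_A)\,1\{D_{R',x_A}(I_B)\leq2k\}.
\]
By Markov's inequality, the average of $g_{R'}$ over $I_A'$ is at least $\lambda_{R'}/2$. By the inductive hypothesis, $\sum_{R'}g_{R'}\leq2k$. Therefore
\[
\widetilde D_R^{A,k}(P_A)=\frac1{4k}\sum\big\{\lambda_{R'}:R'\text{ satisfies \eqref{cross} and }I_A'\supset P_A\big\}
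\]
is a $1$-count on $I_A$. For $P\subset R$ define
\[
D_R(P)=1+\sum_{P\subset R'\subset R}\lambda_{R'}+\sum_{A\sqcup B=[n]}\Big(1+\sum_k\widetilde D_R^{A,k}(P_A)\Big)D_R^B(P_B).
\]
This is a $C(\log2K)^C$-count on $R$. When $n=1$, the last sum is empty.

Fix $P$ and $k_0\leq K$, and consider the rectangles $R\supset P$ with $D_R(P)\leq k_0$. They satisfy $1\leq D_R^B(P_B)\leq k_0$. Split them into at most $C(\log2K)^C$ classes, so that within a class
\[
k_B/2<D_R^B(P_B)\leq k_B\qquad\text{for every }B,
\]
where the $k_B\leq K$ are fixed powers of two.

Let $R,R'$ belong to one class. Their sides are nested in each parameter. So either one contains the other, or $I_A'\subset I_A$ and $I_B'\supset I_B$ for some splitting $A\sqcup B$. In the second case \eqref{cross} holds with $k=k_B$, because $D_{R'}^B(I_B)\leq D_{R'}^B(P_B)$.

For fixed $R$, the rectangles $R'\subset R$ of the class have total weight at most $k_0$. Those that correspond to a given splitting have total weight at most
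\[
4k_B\widetilde D_R^{A,k_B}(P_A)\leq8\widetilde D_R^{A,k_B}(P_A)D_R^B(P_B)\leq8k_0.
\]
Summing $\lambda_R\lambda_{R'}$ over all pairs, we see that the total weight $\mu$ of the class satisfies $\mu^2\lesssim k_0\mu$.
\end{proof}

\subsection{Carleson embedding}

\begin{prop}\label{embed}
Suppose that $\lambda_P\geq0$ and $\sum_{P\subset\Omega}\lambda_P|P|\leq|\Omega|$ for every union of rectangles $\Omega$. For each $P$ let $P'\subset P$ be a rectangle with $|P'|\gtrsim|P|$. Then
\[
\sum_P\lambda_P|P|\frac{|f_{P'}|^2}{\sigma_{P'}}\lesssim QL^C\int|f|^2w.
\]
\end{prop}

\begin{proof}
We first treat packings, with $P'=P$. We have $\sigma_R\leq Q/w_R\leq Q((\sigma^{1/2})_R)^2$. So a packing inside $\Omega$ satisfies
\begin{equation}\label{first}
\int N_e\,\sigma\leq Q\int M(\sigma^{1/2}1_\Omega)^2\lesssim Q\sigma(\Omega).
\end{equation}
Write $Q_1$ for a quantity of the form $QL^C$. We claim that every packing satisfies
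\begin{equation}\label{moment}
\int N_e^r\,\sigma\lesssim Q_1^{r-1}\int N_e\,\sigma,\qquad r=1,\tfrac32,2,\tfrac52,3.
\end{equation}
This is trivial for $r=1$. Assume it for $r$, and apply Lemma \ref{overlap}. If $N_e(x)>K$, then the rectangles $R\ni x$ with $D_R(x)>K/2$ have total weight at least $K/2$. Applying \eqref{moment} and \eqref{first} to each count $D_R$, we get
\[
K^{r+1}\sigma\{N_e>K\}\lesssim\sum_R\lambda_R\int D_R^r\,\sigma\lesssim(\log2K)^CQ_1^r\int N_e\,\sigma.
\]
Multiply by $K^{-1/2}$ and sum over the powers of two $K\geq Q_1/2$. The region $\{N_e\leq Q_1\}$ is handled trivially. This gives \eqref{moment} for $r+1/2$.

Now write $f=g\sigma$. Let $e^t$ be the part of $e$ on which $|f_R|/\sigma_R>t$, and put $\mu(t)=\int N_{e^t}\sigma$. By \eqref{moment} with $r=3$,
\[
t\mu(t)\leq\int N_{e^t}|g|\sigma\lesssim\|g\|_{L^{3/2}(\sigma)}\big(Q_1^2\mu(t)\big)^{1/3}.
\]
Thus $\mu(t)\lesssim Q_1t^{-3/2}\int|g|^{3/2}\sigma$. Marcinkiewicz interpolation with the trivial $L^\infty$ bound proves the proposition for packings.

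For the general case we use the selection procedure of \cite{CF}. Go through all rectangles in decreasing order of $x_R=|f_R|^2/\sigma_R$. Select $R$ if more than half of it is not covered by the earlier selected rectangles. The indicators of these uncovered parts form a packing with weights at least $1/2$.

Let $U_t$ be the union of the selected rectangles with $x_R>t$. If $x_{P'}>t$, then $M1_{U_t}\gtrsim1$ on $P$. Hence
\[
\sum_{x_{P'}>t}\lambda_P|P|\lesssim|U_t|\leq\sum_{R\text{ selected},\ x_R>t}|R|.
\]
Integrate in $t$ and use the case of packings.
\end{proof}

\subsection{Integration by parts}

\begin{lem}\label{parts}
Let $0<\eps\leq1/2$ and $s=1-\eps$. Let $u>0$, and let $F,G^1,\dots,G^m$ take values in Hilbert spaces. Denote by $Y^*(P)$ the maximum of $|F_{P'}|^2u_{P'}^{-s}$ over the children $P'$ of $P$. Then
\[
\sum_R|R|\frac{\partial F(R)^2}{u_R^s}\prod_j|G_R^j|^2\lesssim_m\eps^{-2n}\sum_{A_1,\dots,A_m\subset[n]}\ \sumD{D}_P|P|\,Y^*(P)\prod_j\partial_{A_j}G^j(P)^2,
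\]
where $D=A_1\cup\dots\cup A_m$.
\end{lem}

\begin{proof}
Let $n=1$. Fix a cube $I$ and one of its children. Let $F(t),u(t),G^j(t)$, for $0\leq t\leq1$, move linearly from the averages over $I$ to the averages over the child. Put
\[
\Phi=|F|^2u^{-s},\qquad\Gamma=\prod_j|G^j|^2,\qquad a=F',\qquad z=Fu'/u,
\]
and $\Xi=u^{-s}(|a|^2+|z|^2)$. Then
\[
\Phi''=u^{-s}\big(2|a|^2-4s\operatorname{Re}\pair az+s(s+1)|z|^2\big)\geq\frac\eps4\,\Xi,
\]
because this quadratic form has determinant $2s\eps\geq\eps$ and trace at most $4$. Also $|\Phi'|\lesssim(\Phi\,\Xi)^{1/2}$, and $\Phi\leq Y^*(I)$ by convexity. If
\[
\widehat\Gamma=\sum_{\emptyset\neq J\subset[m]}\ \prod_{j\in J}\partial G^j(I)^2\prod_{j\notin J}|G_I^j|^2,
\]
then $|\Gamma'|\lesssim(\Gamma\widehat\Gamma)^{1/2}$ and $|\Gamma''|\lesssim\widehat\Gamma$. Young's inequality therefore gives
\[
(\Phi\Gamma)''\geq\frac\eps8\,\Xi\,\Gamma-C_m\eps^{-1}Y^*(I)\widehat\Gamma.
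\]

We have $u(t)\lesssim u_I$. Since $\Gamma$ is a nonnegative polynomial of degree at most $2m$, we also have $\int_0^1(1-t)\Gamma\,dt\gtrsim\Gamma(0)$. Apply Taylor's formula and take the average $\E$ over the children. The linear terms cancel, and we obtain
\[
c_m\eps\frac{\partial F(I)^2}{u_I^s}\Gamma(0)\leq\E(\Phi\Gamma)(1)-(\Phi\Gamma)(0)+C_m\eps^{-1}Y^*(I)\widehat\Gamma.
\]
Multiply by $|I|$ and sum. The telescoping part is at most $\int|F|^2u^{-s}\prod|G^j|^2$, which is the term $D=\emptyset$. The other terms are those with $D=\{1\}$.

For general $n$, let $B=\{2,\dots,n\}$ and fix $I_B$. Apply the case $n=1$ to $\Delta_{I_B}F$, $u_{I_B}$ and $G^j_{I_B}$. Bound the maximum over children by a sum, and then sum over $I_B$. Every resulting term has the form of the left side in $n-1$ parameters:
\begin{itemize}
\item either $x_1$ is frozen in all the functions;
\item or $F$ and $u$ are averaged over a child of a cube $I_1$, and each $G^j$ is replaced by $\Delta_{I_1}G^j$ or by $G^j_{I_1}$, with at least one difference occurring.
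\end{itemize}
Induction completes the proof.
\end{proof}

\subsection{The energy estimate}

\begin{prop}\label{energy}
Let $A,B\subset[n]$, and let $v=w^t$ with $|t|\leq1/(20L)$. Then
\[
\sumD{A\cup B}_P|P|\,\frac{\partial_Af(P)^2}{\sigma_P}\,\frac{\partial_Bv(P)^2}{v_P^2}\lesssim QL^C\int|f|^2w.
\]
\end{prop}

\begin{proof}
Put $\eps=1/(10L)$, $s=1-\eps$ and $\tilde v=w^{\eps/2-t}$. By \eqref{power}, $\sigma_P^{-\eps}v_P^{-2}\approx\tilde v_P^2$. Let $A_0=A\setminus B$.

For a child $I_B'$ of $I_B$, let $\widehat P$ be obtained from $P$ by replacing $I_B$ with $I_B'$. Differences and averages over $I_B$ are bounded linear combinations of averages over its children. Also $\sigma_{\widehat P}\lesssim\sigma_P$. So the summand is at most a constant times
\[
|P|\sum_{I_B'}\frac{\partial_{A_0}f(\widehat P)^2}{\sigma_{\widehat P}^s}\;\tilde v_P^2\;\partial_Bv(P)^2.
\]
Fix $I_B$, $I_B'$ and the variables outside $A\cup B$. Apply Lemma \ref{parts} in the parameters $A_0$, with
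\[
F=f_{I_B'},\qquad u=\sigma_{I_B'},\qquad G^1=\tilde v_{I_B},\qquad G^2=\Delta_{I_B}v.
\]
Since $\sigma_{P'}^\eps\lesssim(\tilde v_Pv_P)^{-2}$ for every child $P'$ of $P$, we are left with $L^C$ times finitely many sums of the form
\[
\sumD{A_1\cup A_2}_P\lambda_P|P|\max_{P'}\frac{|f_{P'}|^2}{\sigma_{P'}},\qquad
\lambda_P=\frac{\partial_{A_1}\tilde v(P)^2}{\tilde v_P^2}\,\frac{\partial_{A_2}v(P)^2}{v_P^2}.
\]

By Jensen's inequality, $|P|\tilde v_P^{-2}v_P^{-2}\leq\int_P\tilde v^{-2}v^{-2}$. Hence \eqref{hybrid} gives
\[
\sumD{A_1\cup A_2}_{P\subset\Omega}\lambda_P|P|\lesssim\big\|\tilde v^{-1}\cS_{A_1'}(\tilde v1_\Omega)\big\|_4^2\,\big\|v^{-1}\cS_{A_2'}(v1_\Omega)\big\|_4^2\lesssim|\Omega|.
\]
In the last step we used that $\tilde v^{-4}$ and $v^{-4}$ have bounded $A_2$ characteristics, by \eqref{power}. Proposition \ref{embed} finishes the proof.
\end{proof}

We can now prove Theorem \ref{SIO}. Taking $A=[n]$ and $B=\emptyset$ gives
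\[
\mathcal E_\sigma(f):=\sum_R|R|\frac{\partial f(R)^2}{\sigma_R}\lesssim QL^C\int|f|^2w.
\]
Since $w_R\leq Q/\sigma_R$, this proves the bound for $\cS$. For a cancellative shift, the Cauchy--Schwarz inequality gives
\begin{align*}
|\pair{Sf}g|&\lesssim\sum_K\frac1{|K|}\Big(\sum_I|I|\,\partial f(I)\Big)\Big(\sum_J|J|\,\partial g(J)\Big)\\
&\leq\sum_K(\sigma_Kw_K)^{1/2}\Big(\sum_I|I|\frac{\partial f(I)^2}{\sigma_I}\Big)^{1/2}\Big(\sum_J|J|\frac{\partial g(J)^2}{w_J}\Big)^{1/2}\\
&\leq Q^{1/2}\mathcal E_\sigma(f)^{1/2}\mathcal E_w(g)^{1/2}.
\end{align*}
The energy estimate applies with $w$ and $\sigma$ interchanged. So $S$ has norm $\lesssim Q^{3/2}L^C$, uniformly in the grid and the complexity. The representation theorem gives the same bound for $T$. \qed

\section{Proof of Theorem \ref{Max}}\label{maximal}

Let $f\geq0$. Normalize $\int f^2w=1$, and put $\Omega_k=\{Mf>2^k\}$. Our goal is to improve the bound
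\begin{equation}\label{apriori}
\sum_k4^kw(\Omega_k)\lesssim Q^C,
\end{equation}
which follows from \eqref{crude}.

\subsection{Sets with an efficient cover}

For $\Theta\geq Q$ let $\eps=1/(10\log\Theta)$ and $v=w^{-\eps/2}$. For an integer $m\geq1$ define
\[
\cT_{m,\Theta}(x)=\sum_{A_1,\dots,A_m,B}\ \sumD{D}_{P\ni x}t_P,\qquad t_P=\frac{\partial_Bv(P)^2}{v_P^2}\prod_{j=1}^m\partial_{A_j}f(P)^2,
\]
where $D=A_1\cup\dots\cup A_m\cup B$.

\begin{lem}\label{cover}
Suppose that $X$ is covered by a family $\mathcal R$ of rectangles with $f_R\geq\gamma$, and that $\sum_{R\in\mathcal R}w(R)\leq\Theta w(X)$. Then
\[
\gamma^{2m}w(X)\lesssim_m(\log\Theta)^{2n+1}\int_X\cT_{m,\Theta}\,w.
\]
\end{lem}

\begin{proof}
The overlap $N=\sum_{R\in\mathcal R}1_R$ lies between $1$ and $2\Theta$ on at least half of $X$, measured by $w$. So there are $N_0\geq1$ and $X'\subset X$ such that $N_0\leq N<2N_0$ on $X'$ and $w(X')\gtrsim w(X)/\log\Theta$.

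Put $u=w1_{X'}$. Choose a cancellative Haar function $h_R$ for each $R\in\mathcal R$, and define the $\ell^2(\mathcal R)$-valued function
\[
F=N_0^{-1/2}\,u\,(\operatorname{sign}h_R)_{R\in\mathcal R}.
\]
Then $|F|\leq2u$, and $\partial F(R)\geq N_0^{-1/2}u_R$ for $R\in\mathcal R$. Apply Lemma \ref{parts} with $G^1=\dots=G^m=f$ and $G^{m+1}=v$. (Add a positive constant to $u$, and let it tend to zero.)

We have $N_0^{-1}\sum_Ru(R)\geq w(X')$. The rectangles with $u_R<\Theta^{-3}w_R$ contribute at most $\Theta^{-2}w(X)\leq w(X')/2$ to this sum. The others satisfy $u_R^\eps v_R^2\gtrsim1$, by \eqref{power}. Hence the left side in Lemma \ref{parts} is $\gtrsim\gamma^{2m}w(X')$.

On the right side, $Y^*(P)\lesssim u_P^{1+\eps}\lesssim u_Pv_P^{-2}$. So that side is $\lesssim\eps^{-2n}\int\cT_{m,\Theta}\,u$.
\end{proof}

\subsection{Decomposition of the level sets}

Let $h=\sum_A\cS_Af$. For a number $\Lambda\geq1$, put
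\[
V_k=\big\{M1_{\{h>\Lambda2^k\}}\leq1/2\big\},\qquad X_k=(\Omega_k\setminus\Omega_{k+1})\cap V_k.
\]
By \eqref{crude}, $\sum_k4^kw(V_k^c)\lesssim Q^C\Lambda^{-2}$. Fix $\Lambda=Q^C$ so that this is $\lesssim1$. It remains to estimate $\sum_k4^kw(X_k)$.

Let $K=Q^{\eta/2}$, and let $\delta=Q^{-C_1}$, with $C_1\geq1$ to be chosen. We split $X_k$ into three parts.

\begin{enumerate}
\item As long as possible, select a rectangle $R$ with $f_R>2^k/K$ in which the part of $X_k$ not yet covered has $w$-measure at least $\delta w(R)$. Let $X_k'$ be the part of $X_k$ covered in this way, and put $Z_k=X_k\setminus X_k'$.
\item Repeat the procedure for the set $Z_k$, now using rectangles with $f_R>2^k$ and the threshold $e^{-Q^3}$. Let $Z_k'$ be the covered part, and put $Z_k''=Z_k\setminus Z_k'$.
\end{enumerate}

By construction, Lemma \ref{cover} applies to $X_k'$ with $\Theta=1/\delta$, and to $Z_k'$ with $\Theta=e^{Q^3}$. Since the procedures have stopped,
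\begin{align}
w(P\cap Z_k)&\leq\delta w(P)&&\text{if }f_P>2^k/K,\label{stop1}\\
w(P\cap Z_k'')&\leq e^{-Q^3}w(P)&&\text{if }f_P>2^k.\label{stop2}
\end{align}

\subsubsection{The sets $X_k'$}
These give the main term. They are disjoint. So Lemma \ref{cover} with $m=1$, the inequality $w_P\leq Q/\sigma_P$ and Proposition \ref{energy} give
\begin{equation}\label{main}
\sum_k4^kw(X_k')\lesssim K^2L^C\int\cT_{1,1/\delta}\,w\lesssim K^2Q^2L^C.
\end{equation}

\subsubsection{The sets $Z_k'$}
We use Lemma \ref{cover} with a large $m\geq n+2$. Here $\eps=Q^{-3}/10$, so \eqref{RH} is available. No exponent of $Q$ below depends on $m$ or $C_1$.

Fix $A_1,\dots,A_m,B$. A rectangle meeting $X_k$ has $f_P\leq2^{k+1}$, and $t_P=0$ if $f_P=0$. For $i\geq0$, let $\mathcal P_i$ consist of the $D$-rectangles that meet $X_k$ and satisfy $2^{k-i}<f_P\leq2^{k-i+1}$. They are contained in $\Omega_{k-i}$.

Let $P\in\mathcal P_i$. Since $P$ meets $V_k$, we have $h\leq\Lambda2^k$ on at least half of $P$. By Chebyshev's inequality for $\sigma$, we have $w\geq w_P/(4Q)$ on at least three quarters of $P$. Therefore
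\[
w(P)v_P^{-2}\approx|P|w_P^{1+\eps}\lesssim Q^2\int_{P\cap\{h\leq\Lambda2^k\}}w^{1+\eps}.
\]
Choose disjoint subsets $A_j'\subset A_j$ and $B'\subset B$ with union $D$. At most $n$ of the sets $A_j'$ are nonempty. For $m-n$ indices with $A_j'=\emptyset$, use $\partial_{A_j}f(P)\lesssim f_P$. Treat the other $n$ factors, and the factor containing $v$, as in \eqref{hybrid}. This gives
\begin{align*}
\sum_{P\in\mathcal P_i}t_Pw(P)&\lesssim Q^2\,4^{(k-i)(m-n)}(\Lambda2^k)^{2n}\int\cS_{B'}(v1_{\Omega_{k-i}})^2w^{1+\eps}\\
&\lesssim Q^C4^{km}4^{-i(m-n)}w(\Omega_{k-i}),
\end{align*}
where the last step uses \eqref{crude}, \eqref{RH} and $v^2w^{1+\eps}=w$.

Put $\delta_i=\delta$ if $2^i\leq K$, and $\delta_i=1$ otherwise. By \eqref{stop1}, $w(P\cap Z_k')\leq\delta_iw(P)$ for $P\in\mathcal P_i$. So Lemma \ref{cover} yields
\[
4^kw(Z_k')\lesssim_mQ^C\sum_{i\geq0}\delta_i\,4^{-i(m-n-1)}\,4^{k-i}w(\Omega_{k-i}).
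\]
Summing over $k$ and using \eqref{apriori}, we get
\[
\sum_k4^kw(Z_k')\lesssim_mQ^C\big(\delta+K^{-2(m-n-1)}\big).
\]
This is $\lesssim_\eta1$ once $C_1$ is large and $m$ is large in terms of $\eta$.

\subsubsection{The sets $Z_k''$}
We use the iteration behind the Solyanik estimates of \cite{HP}. For $E\subset R$, the Cauchy--Schwarz inequality gives $(|E|/|R|)^2\leq Qw(E)/w(R)$. So by \eqref{stop2}, every $R$ with $f_R>2^k$ satisfies
\[
|R\cap Z_k''|\leq\kappa^n|R|,\qquad\kappa=(Qe^{-Q^3})^{1/(2n)}.
\]
Put $U_0=\Omega_k\setminus Z_k''$ and $U_j=\{M_{\{j\}}1_{U_{j-1}}\geq1-\kappa\}$ for $1\leq j\leq n$. These sets increase.

For $j<n$, Chebyshev's inequality shows inductively that $R\setminus U_j\subset I_1\times\dots\times I_j\times Y_j$, where $Y_j\subset I_{j+1}\times\dots\times I_n$ has relative measure at most $\kappa^{n-j}$. At the last step we get $R\subset U_n$. Hence $Z_k''\subset U_n\setminus U_0$.

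Applying \eqref{RH} to the maximal cubes in the $j$th variable gives
\[
w(U_j\setminus U_{j-1})\lesssim\kappa^{c/Q}w(U_j)\leq e^{-c'Q^2}w(U_j).
\]
It follows that $w(Z_k'')\lesssim e^{-c'Q^2}w(\Omega_k)$. By \eqref{apriori}, $\sum_k4^kw(Z_k'')\lesssim1$.

Together with \eqref{main}, we have shown that $\int(Mf)^2w\lesssim_\eta Q^{2+\eta}L^C$. This proves Theorem \ref{Max}. \qed

\section{Proof of Theorem \ref{Low}}\label{lower}

We combine Bohr's configuration of rectangles through a point with a long one-parameter chain. The chain is transplanted to $\R^n$ by rapid oscillation, in the spirit of Nazarov's remodeling \cite{Na}.

\subsection{One block}

Let $q$ be a large prime. Put $\ell=\log q$ and $\alpha=\kappa q\ell^{1-n}$, where $\kappa$ is a small constant. Divide $\T^n=(\R/\Z)^n$ into cubes of side $1/q$, which we call pixels. For $a\in\Z_q^n$ define
\[
\varphi(y)=\sum_{c=1}^na_c\lfloor qy_c\rfloor\bmod q,\qquad\mu=\alpha1_{\{\varphi=0\}}.
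\]
If all $a_c$ are nonzero, then $\varphi$ is uniformly distributed in $\Z_q$ on every coordinate circle. We identify functions on $\Z_q$ with their compositions with $\varphi$.

On a pixel where $\varphi=t$, the average of the periodic $n$-fold Hilbert transform $H\mu$ equals
\[
\tilde\mu(t)=\alpha\sum_{m\in\Z_q^n}\mathbf k(m)\,1\{a\cdot m=t\},\qquad\mathbf k(m)=\prod_ck(m_c).
\]
Here $k(j)=q\int_{j/q}^{(j+1)/q}\int_0^{1/q}\cot\pi(x-y)\,dy\,dx$. It is odd, satisfies $|k(j)|\lesssim1/|j|$ for $1\leq|j|\leq q/2$, and satisfies $|k(j)|\gtrsim1/|j|$ for $1\leq|j|\leq q/4$.

\begin{lem}\label{lattice}
If $\kappa$ is small enough, then for every large $q$ there is an $a$ with nonzero entries such that $|\tilde\mu(t)|>1/2$ for at least $c\kappa q$ values of $t$.
\end{lem}

\begin{proof}
Let $\mathcal M(\tau)=\{m:\alpha|\mathbf k(m)|>\tau\}$. Counting lattice points under a hyperboloid gives $\#\mathcal M(\tau)\lesssim\kappa q/\tau$ for all $\tau>0$, and $\#\mathcal M(1)\gtrsim\kappa q$.

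Choose $(a,t)$ uniformly in $\Z_q^{n+1}$. The events $\{a\cdot m=t\}$ have probability $1/q$ and are pairwise independent. Fix $0<\tau<1$. We have the following estimates.
\begin{itemize}
\item Some event with $m\in\mathcal M(1)$ occurs with probability $\gtrsim\kappa$.
\item Two events with $m\in\mathcal M(\tau)$ occur with probability $\lesssim(\kappa/\tau)^2$.
\item The part of the sum $\tilde\mu(t)$ over $m\notin\mathcal M(\tau)$ has mean zero, by oddness, and variance $\lesssim\kappa\tau$. So its modulus exceeds $1/2$ with probability $\lesssim\kappa\tau$.
\end{itemize}
Choose $\tau$ small, and then $\kappa$ small. Then $|\tilde\mu(t)|>1/2$ with probability $\gtrsim\kappa$. The probability that some $a_c$ vanishes is at most $n/q$, which is negligible.
\end{proof}

Fix such $\kappa$ and $a$. Replacing $H$ by $-H$ if necessary, we may assume that $\tilde\mu>1/2$ on a fixed positive proportion of $\Z_q$.

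Let $M_\#$ be the strong maximal operator over rectangles of pixels in $\R^n$, acting on periodic functions. It maps functions of $\varphi$ to functions of $\varphi$. On $L^p(\T^n)$ with $p=1+1/\ell$, its norm is at most $J/2$ for some integer $J\approx\ell^n$. Define
\[
\theta=1+\theta_0,\qquad\theta_0=\sum_{i\geq0}J^{-i}M_\#^i\mu.
\]
Then
\[
M_\#\theta\leq J\theta,\qquad\mu\leq\theta_0\leq2\alpha,\qquad\int\theta_0\leq2\|\mu\|_p\lesssim\ell^{1-n}.
\]
The weak type $L(\log L)^{n-1}$ inequality of \cite{JMZ} gives $|\{M_\#\theta_0>\lambda\}|\lesssim1/\lambda$ for $\lambda\geq1$. So there is a set $\Gamma\subset\Z_q\setminus\{0\}$, of density $\rho$ with $1\lesssim\rho\leq1/2$, on which
\[
\tilde\mu>1/2\qquad\text{and}\qquad M_\#\theta\lesssim1.
\]

Put $b=\mu-\frac{\alpha}{q(1-\rho)}1_{\Gamma^c}$. This function vanishes on $\Gamma$ and has mean zero on every coordinate circle. Its second term has size $O(\ell^{1-n})$. So for large $q$,
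\begin{equation}\label{block}
\int b^2/\theta\lesssim\ell^{1-n},\qquad\E\big(Hb\,\big|\,\varphi\in\Gamma\big)\geq\frac14.
\end{equation}

\subsection{A chain of blocks}

On $(\T^n)^J$, with variables $y^0,\dots,y^{J-1}$, write $\varphi_k=\varphi(y^k)$. Let $\tau$ be the first $k$ with $\varphi_k\notin\Gamma$, and let $\tau=J$ if there is none. Define
\[
W=\frac{\rho^{-\tau}}{\theta(\varphi_\tau)}\quad\text{if }\tau<J,\qquad W=J\rho^{-J}\quad\text{if }\tau=J.
\]

A \emph{multiscale average} is specified as follows. For each coordinate $c$, choose $0\leq k_c\leq J$. Freeze $y_c^k$ for $k<k_c$, average $y_c^{k_c}$ over a real interval, and average $y_c^k$ over the circle for $k>k_c$.

\begin{lem}\label{multi}
For every multiscale average, $\langle W\rangle\langle W^{-1}\rangle\lesssim J$.
\end{lem}

\begin{proof}
Let $k=\min k_c$. If $k=J$, or if one of the frozen values $\varphi_0,\dots,\varphi_{k-1}$ is outside $\Gamma$, then $W$ is constant and there is nothing to prove.

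Otherwise, in each generation after $k$, at least one coordinate is averaged over the circle. So $\varphi_{k+1},\varphi_{k+2},\dots$ are uniform and independent, conditionally on $y^k$. Averaging over them gives
\[
\E(W^{-1}\mid y^k)\lesssim\rho^k\theta(\varphi_k),\qquad
\E(W\mid y^k)\lesssim\begin{cases}J\rho^{-k},&\varphi_k\in\Gamma,\\ \rho^{-k}/\theta(\varphi_k),&\varphi_k\notin\Gamma.\end{cases}
\]
It remains to average $y^k$ over a box, possibly degenerate. At the cost of a factor $3^n$ in each average, replace the box by the union of the pixels it meets.

If one of these pixels has $\varphi\in\Gamma$, then the average of $\theta$ is $\lesssim1$, and the product is $\lesssim J$. If not, the product is $\lesssim\langle\theta\rangle\langle1/\theta\rangle\leq J$, because $M_\#\theta\leq J\theta$.
\end{proof}

As test functions we take
\[
F=\sum_{k<J}1_{\{\tau\geq k\}}b(y^k),\qquad G=W1_{\{\tau=J\}},
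\]
and we put $\widetilde F=\sum_{k<J}1_{\{\tau\geq k\}}(Hb)(y^k)$. The $k$th term of $F$ is supported on $\{\tau=k\}$. So \eqref{block} gives
\begin{equation}\label{test}
\int F^2W\lesssim J\ell^{1-n},\qquad\int G^2/W=J,\qquad\int\widetilde FG\geq J^2/4.
\end{equation}

\subsection{Transplantation}

Let $W_1=\exp(\zeta*\log W)$, where $\zeta$ is a continuous probability density on $(\T^n)^J$ concentrated near $0$. The class of multiscale averages is translation invariant. So by H\"older's inequality, Lemma \ref{multi} also holds for $W_1$. If $\zeta$ is concentrated enough, then \eqref{test} holds with $W_1$ in place of $W$, up to constants.

For a large integer $\beta$ put
\[
\pi_\beta(x)=(\beta x,\beta^2x,\dots,\beta^Jx),\qquad w_\beta=W_1\circ\pi_\beta.
\]
Given an interval $I$ in one coordinate, let $k$ be the first index with $\beta^{k+1}|I|\geq\beta^{-1/2}$, or $k=J$ if there is none. The generations before $k$ vary by at most $\beta^{-1/2}$ on $I$. Each generation after $k$ runs through at least $\beta^{1/2}$ periods, and during one period the preceding generations vary by $O(1/\beta)$.

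Since $W_1^{\pm1}$ are uniformly continuous, it follows that the averages of $w_\beta^{\pm1}$ over a rectangle differ by $o(1)$ from one multiscale average of $W_1^{\pm1}$. This holds uniformly over rectangles as $\beta\to\infty$. Hence $[w_\beta]_{A_2}\lesssim J$ for large $\beta$.

Let $\chi$ be a real Schwartz function with $\|\chi\|_2=1$. Put $f_\beta=\chi\cdot(F\circ\pi_\beta)$ and $g_\beta=\chi\cdot(G\circ\pi_\beta)$. By equidistribution,
\[
\int f_\beta^2w_\beta\to\int F^2W_1,\qquad\int g_\beta^2/w_\beta\to\int G^2/W_1.
\]

Consider a Fourier mode of the $k$th term of $F$. Its frequency $\nu$ in the variable $y^k$ has no zero coordinate, since $b$ has mean zero on coordinate circles. After composition with $\pi_\beta$, every coordinate of the resulting frequency tends to infinity with the sign of the corresponding coordinate of $\nu$. So $H$ acts on $\chi$ times this mode as multiplication by its symbol at $\nu$, up to an error tending to zero in $L^2$. Approximating $F$ in $L^2$ by finite sums of such modes, we obtain
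\[
\pair{Hf_\beta}{g_\beta}\to\int\widetilde FG.
\]
By \eqref{test}, for large $\beta$,
\[
\|H\|_{L^2(w_\beta)\to L^2(w_\beta)}\gtrsim\frac{J^2}{(J\ell^{1-n})^{1/2}J^{1/2}}=J\ell^{(n-1)/2}\approx J^{\frac32-\frac1{2n}}.
\]
Letting $q\to\infty$ proves Theorem \ref{Low}. \qed

\section{Some discussion of the remaining gaps}

For fixed $n\geq2$, Theorems \ref{SIO} and \ref{Low} leave a gap of $1/(2n)$ in the exponent of the $n$-fold Hilbert transform. We expect the lower bound to be the truth, but have not proved it. In our proof the energy estimate is applied separately to $w$ and $\sigma$. Closing the gap would require using the fact that both estimates are applied on the same rectangles.

Theorem \ref{SIO} does not cover the partial and mixed paraproducts that occur for a general operator in Ou's class. For the strong maximal function, Corollary \ref{Lp} identifies the optimal exponent only when $p\leq2$. Finally, we have not tried to determine the correction factors hidden in $Q^\eta$ and $L^C$.

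\end{document}
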